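\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newcommand{\proclaim}[2]{\medbreak\noindent{\bf #1} {\sl #2}\medbreak}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathcal P}
\newcommand{\MM}{\mathcal M}
\newcommand{\FF}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\TT}{\mathcal T}
\newcommand{\NN}{\mathcal N}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title[Phase-Parameter relation for multimodal polynomials]
{Phase-parameter relation and the Collet-Eckmann condition for multimodal
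polynomials with diverging multipliers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We relate the phase space and the parameter space of real polynomials with any
number of real critical points, under a hypothesis on periodic orbits alone:
only finitely many cycles have multiplier below any given bound. We deduce that
almost every such polynomial is hyperbolic or Collet-Eckmann. No lower bound on
derivatives along critical orbits is assumed. Thus, for almost every multimodal
polynomial, either the multipliers grow exponentially with the period or
infinitely many of them stay bounded. Also, almost every Topological
Collet-Eckmann polynomial is Collet-Eckmann. We do not prove the Palis
conjecture for multimodal polynomials, but its Collet-Eckmann form becomes
equivalent to the assertion that the second alternative has measure zero.
\end{abstract}

\maketitle
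\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\PP$ be the space of complex polynomials
$\pm x^d+\lambda_{d-2}x^{d-2}+\dots+\lambda_0$, where $d\ge2$. A real $f\in\PP$
is {\it multimodal} if it has $d-1$ distinct real critical points, all with
bounded orbits. It then preserves an interval $I$ which contains them. We endow
the set $\MM$ of multimodal polynomials with the Lebesgue measure of
$\R^{d-1}$. A critical point is {\it free} if it is not attracted to a
hyperbolic attracting cycle. We call $f$ {\it hyperbolic} if no critical point
is free, and {\it Collet-Eckmann} if it has no neutral cycle and
$$
\liminf_{n\to\infty}\frac1n\ln|Df^n(f(c))|>0
$$
for each free critical point $c$.

When $d=2$, almost every map is hyperbolic or Collet-Eckmann, by the work of
Lyubich \cite{L1}, \cite{L2} and of Avila and Moreira \cite{AM1}. Behind this
result is a comparison between the phase space and the parameter space, the
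{\it Phase-Parameter relation}, which Avila and Moreira extended in \cite{AM2}
to all non-trivial analytic families of unimodal maps (see also \cite{ALM}, and
\cite{ALS}, \cite{AL} for critical points of higher order). The same dichotomy
is expected for $d\ge3$, as a strong form of the Palis conjecture \cite{P}, but
much less is known. Hyperbolic maps are dense \cite{KSS}, and solenoids of
bounded type are exceptional \cite{Sm}. The closest result to ours is due to Gao
and Shen \cite{GS}: almost every polynomial which satisfies the summability
condition $\sum_n|Df^n(f(c))|^{-1}<\infty$ at all critical points is
Collet-Eckmann. Their proof starts from the transversality theorem of Levin
\cite{Le}, which also needs summability.

Here we make no assumption on the growth of derivatives along critical orbits.
Let us say that $f$ has {\it diverging multipliers} if, for every $K$, only
finitely many cycles of $f$ in $\C$ have multiplier of modulus at most $K$.
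This allows, for instance, one critical orbit to come extremely close to another
critical point. Let $\FF\subset\MM$ be the set of non-hyperbolic maps which have
no neutral cycle, for which no critical value ever lands on a critical point,
and for which every free critical orbit accumulates on some critical point.
Almost every non-hyperbolic map belongs to $\FF$ (Lemma \ref{typical}).

\proclaim{Theorem A.}{The Phase-Parameter relation holds at every $f\in\FF$ with
diverging multipliers.}

The precise definition is in \S\ref{phpa}. Roughly, there are holomorphic
coordinates near $f$ in which the free critical values sweep small windows
independently of one another, while the preimages of the critical points in
those windows hardly move. Our main result is an application of this relation.

\proclaim{Theorem B.}{Almost every $f\in\MM$ with diverging multipliers is
hyperbolic or Collet-Eckmann.}

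\subsection{Application: a gap for multipliers}

\proclaim{Corollary C.}{For almost every $f\in\MM$, exactly one of the following
holds.
\begin{enumerate}
\item $f$ is hyperbolic or Collet-Eckmann, and there is $\chi>0$ such that every
repelling cycle of period $p$ has multiplier of modulus at least $e^{\chi p}$.
\item There are infinitely many cycles whose multipliers lie in a bounded set.
\end{enumerate}}

With several critical points, the Topological Collet-Eckmann condition is
strictly weaker than the Collet-Eckmann condition \cite{PRS}, \cite{Mi}. The
next corollary says that the difference is not seen by Lebesgue measure.

\proclaim{Corollary D.}{Almost every $f\in\MM$ which satisfies the Topological
Collet-Eckmann condition is hyperbolic or Collet-Eckmann. The same is true of
almost every $f\in\MM$ which is backward contracting and expanding away from
critical points.}

The last class contains the summable maps and the finitely renormalizable maps
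with large derivatives, as long as they have no neutral cycle \cite{R},
\cite{LS}, \cite{RS}.

\subsection{What is not proved}

We fall short of the Palis conjecture. By Corollary C, the statement that almost
every $f\in\MM$ is hyperbolic or Collet-Eckmann is {\it equivalent} to the
statement that alternative (2) has measure zero, and we do not prove the latter
for any $d\ge3$. Alternative (2) includes the infinitely renormalizable maps.
Remark \ref{stop} indicates where our method stops.

\subsection{Outline of the proof}

The argument has four parts.

\noindent(1)\, From real and complex bounds we obtain small neighborhoods of the
free critical points whose pullbacks near the critical values are tiny. This is
a form of the backward contraction of Rivera-Letelier \cite{R}, \cite{BRSS}, in
which each critical point has its own scale.

\noindent(2)\, We organize those pullbacks in holomorphic families and
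renormalize them, in the spirit of \cite{L1} and \cite{AM2}. The large branches
form a graph on the critical set. A loop in this graph would give a cycle of
bounded multiplier, so there is none, and this tells us how fast each scale
should shrink.

\noindent(3)\, As in \cite{ALM} and \cite{AM2}, we first obtain the
Phase-Parameter relation for a special family, here made of Gaussian bumps. We
transfer it to polynomials using the contraction of the push-forward of quadratic
differentials, following the scheme of Levin \cite{Le} and Avila \cite{Av}.
Estimates from the special family replace the summability used there.

\noindent(4)\, The parameter exclusion of \cite{J}, \cite{BC}, \cite{T},
\cite{GS} is replaced by one inequality: a sum of powers of the sizes of the
branches decreases on average under renormalization.

\subsection{Structure of the paper}

In \S\ref{prelim} we record two lemmas of complex analysis. Parts (1) and (2)
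occupy \S\ref{multi} and \S\ref{complex}. The special family is built in
\S\ref{special}. Theorem A is proved in \S\ref{phpa}, Theorem B in \S\ref{thmB},
and the corollaries in \S\ref{cors}.

\section{Preliminaries}\label{prelim}

\subsection{General notation}

We write $\D(x,r)$ for a round disk, $\D_r=\D(0,r)$, $\D=\D_1$ and
$[x\pm r]=[x-r,x+r]$. A {\it ball} $M$ is the open unit ball of a complex Banach
space with an isometric conjugation, and $M_t=tM$. Products carry the maximum
norm, and a point counts as a ball. Holomorphic families over $M$ are always
real-symmetric.

\subsection{Functions without zeros}

\begin{lemma}\label{harnack}
Let $\Delta:M\to\D\setminus\{0\}$ be holomorphic, let $\theta\le1/4$, and let
$\lambda,\lambda'\in M_\theta$. Then
$$
|\Delta(\lambda)|\le|\Delta(\lambda')|^{1-4\theta},\qquad
\Big|\ln\frac{\Delta(\lambda)}{\Delta(\lambda')}\Big|\le
C\|\lambda-\lambda'\|\ln\frac1{|\Delta(\lambda')|},
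$$
where $C$ is universal.
\end{lemma}

\begin{proof}
The function $-\ln\Delta$ takes values in the right half-plane. Apply the
Harnack inequality and the Schwarz Lemma.
\end{proof}

\subsection{Polynomial-like maps}

A proper holomorphic map $F:U\to V$ between topological disks $U\Subset V$ has a
fixed point with $|F'|\ge1$. This follows from the Schwarz Lemma in degree one,
and from the Straightening Theorem \cite{DH} in higher degree.

\begin{lemma}\label{pl}
Assume that $V=\D$, that $0\in U\subset\D_r$ with $r<1$, and that $\D_r$
contains $F(0)$ and the critical values of $F$. Then at any fixed point,
$|F'|\le C/\diam F^{-1}(\D_r)$, where $C$ depends only on $r$ and on the degree.
\end{lemma}

\begin{proof}
Let $\psi:\D\to U$ be conformal with $\psi(0)=0$, and let $B=F\circ\psi$. The
set $B^{-1}(\D\setminus\overline\D_r)$ is an annulus of definite modulus around
$B^{-1}(\overline\D_r)\ni0$. So the latter set lies in $\D_{r'}$ for a definite
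$r'<1$. The fixed points lie in $\psi(\D_{r'})$. By the Koebe Theorem their
multipliers are $O(1/|\psi'(0)|)$, while $\diam\psi(\D_{r'})=O(|\psi'(0)|)$.
\end{proof}

\section{Multimodal maps}\label{multi}

Our reference for real dynamics is \cite{MS}. A map $f\in\MM$ has negative
Schwarzian derivative and no wandering intervals. Since all critical values are
real, inverse branches of its iterates are univalent on the half-planes, and
non-real cycles are repelling. If $f$ has no neutral cycle, Ma\~n\'e's Theorem
applies: along orbit segments in $I$ which avoid a given neighborhood of the
critical points and of the attracting cycles, derivatives grow uniformly
exponentially. This property persists for nearby maps.

\subsection{Typical combinatorics}

\begin{lemma}\label{typical}
Almost every $f\in\MM$ is hyperbolic or belongs to $\FF$.
\end{lemma}

\begin{proof}
Multipliers $\pm1$ and relations between critical points occur on countably many
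proper algebraic subsets of $\PP$. It remains to treat non-recurrence, for which
we adapt an argument of \cite[\S8]{AM2}. Fix $\rho>0$ and a critical value $v$.
Let $Z$ be the set of maps without neutral cycles for which $v$ is in the Julia
set and its orbit stays $\rho$-away from the critical points.

If $|Z|>0$, some $f\in Z$ is a density point of $Z$ on each coordinate line
through it. Let $E$ be the set of real points in the Julia set of $f$ whose
orbits stay $\rho/2$-away from the critical points. It is expanding and contains
no interval, so it is porous in $\R$. Along a line $f_t$ it has a holomorphic
motion $h_t$, and for small real $t$, $f_t\in Z$ implies $v(t)\in h_t(E)$.

By \cite[Theorem 1]{Le}, for a summable critical value the series
$\frac d{dt}(v(t)-h_t(v))|_{t=0}$ is non-zero in some direction. So on some
coordinate line $v(t)-h_t(v)=\gamma t+O(t^2)$ with $\gamma\ne0$. If
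$v(t)=h_t(x)$, then Lemma \ref{harnack}, applied to $h_t(x)-h_t(v)$, gives
$x-v=\gamma t(1+o(1))$. Hence $Z$ is porous at $f$ on this line, a
contradiction.
\end{proof}

If $f\in\FF$ has diverging multipliers, the finitely many non-attracting cycles
with multiplier of modulus at most $K$ are all repelling. Hence
\begin{equation}\label{DM}
\text{for $p\ge N(f,K)$, $f^p$ has no fixed point with $1\le|Df^p|\le K$.}
\end{equation}

\subsection{Real and complex bounds}

Let $f\in\FF$. A {\it pullback} of an interval is a component of its preimage in
$\R$ by some $f^n$, $n\ge0$. An open interval $T$ is {\it nice} if
$f^n(\partial T)\cap T=\emptyset$ for $n\ge1$. We denote by $\LL_x(T)$ the
component containing $x$ of the set of points which enter $T$ at a positive
time. The components inside $T$ are the {\it return domains}. The other
components, together with $T$, are the {\it landing domains}. A {\it child} of
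$T$ is a pullback $J\ne T$ such that $J$, but no intermediate interval of the
chain, contains a critical point.

An interval $U$ is {\it $R$-deep} in $T$ if both components of $T\setminus U$
have length at least $R|U|$. A nice interval is {\it $R$-nice} if all its return
domains are $R$-deep in it. We use the following known facts, in which
$\phi(R)\to\infty$ as $R\to\infty$.

\smallskip
\noindent(B1)\, The pullbacks of a small interval around a free critical point
are uniformly small. This is a consequence of the absence of wandering
intervals.

\noindent(B2)\, (Koebe Principle.) If $U$ is $R$-deep in $T$, and $T$ is pulled
back along a chain which meets critical points at most $d$ times, then pullbacks
of $U$ are $\phi(R)$-deep in the pullback of $T$. This applies to any part of a
first landing chain.

\noindent(B3)\, (Van Strien and Vargas \cite{SV}.) If $J$ and $T$ are nice and
$J$ is $R$-deep in $T$, then $\LL_x(J)$ is $\phi(R)$-deep in $\LL_x(T)$ for any
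$x$ which enters $J$. In particular, a return domain which is $R$-deep in $T$
and contains a critical point is $\phi(R)$-nice.

\noindent(B4)\, (Clark, van Strien and Trejo \cite[Theorem 1.1]{CST}.) Let $c$
be recurrent. Suppose that every nice interval containing a critical point of
$\omega(c)$ has only finitely many children containing such a point. Then there
is $\rho>0$ for which one of the following holds.
\begin{enumerate}
\item[(a)] There are arbitrarily small periodic intervals around $c$, whose
return maps have polynomial-like extensions with the same critical points and
modulus at least $\rho$.
\item[(b)] There are arbitrarily small nice intervals $T\ni c$ whose return maps
extend, near $\omega(c)$, to complex box mappings. If $P\supset T$ is the
corresponding Jordan disk, then $P\cap\R=T$, and the set $\omega(c)\cap P$ and
each complex return domain which meets it are surrounded in $P$ by annuli of
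modulus at least $\rho$.
\end{enumerate}

\subsection{Decay of geometry}

The relation $c'\in\omega(c)$ between free critical points is transitive, and
for $f\in\FF$ each free critical point is related to some other one or to
itself. So each of them accumulates on a {\it terminal class}: a set of critical
points which accumulate on one another, on themselves, and on no other critical
point.

\begin{lemma}\label{verynice}
Let $f\in\FF$ have diverging multipliers. Each terminal class contains a point
around which there are, for every $R$, arbitrarily small $R$-nice intervals $T$
with $f(\partial T)$ a single point.
\end{lemma}

\begin{proof}
Let $c$ be in the class. Suppose first that the hypothesis of (B4) fails. Then
some nice $T$ has infinitely many children containing the same point $c'$ of the
class. They shrink to $c'$, since $f$ has no wandering intervals. Let $T'$ be
the largest one, and let $J$, with $f^n(J)\subset T$, be a very small one. By
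(B3), $J$ and all the $\LL_x(J)$ are deep in pullbacks of $T$. So those which
meet $T$ are deep in $T$. A point of $J$ cannot return to $J$ before time $n$,
so $f^n$ maps each return domain of $J$ into one of these intervals. By (B2),
$J$ is $R$-nice with $R$ large.

Suppose now that (B4) applies. In case (a), the polynomial-like maps have degree
at most $2^d$ and connected Julia sets. They are conjugate to polynomials with
connected Julia sets by maps of bounded dilatation. So they have non-attracting
fixed points of bounded multiplier, against (\ref{DM}).

In case (b), identify $(P,c)$ with $(\D,0)$. The set $\omega(c)\cap P$ and the
return domains which meet it lie in a definite $\D_r$. The return map $F$ on the
domain containing $c$ satisfies the hypotheses of Lemma \ref{pl}, with degree at
most $2^d$. By (\ref{DM}), $F^{-1}(\D_r)$ is as small as we wish when $T$ is
small. Let $T'=\LL_c(T)$ and $T''=\LL_c(T')$. Then
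$F(T'')\subset\LL_{F(c)}(T)\subset\D_r$, so $|T''|/\dist(c,\partial T)$ is
small. Since $T'$ is nearly symmetric about $c$, either $T'$ is deep in $T$ or
$T''$ is deep in $T'$. Apply (B3).
\end{proof}

\subsection{Backward contraction at unequal scales}

Let $c_1,\dots,c_b$ be the free critical points and let $v_j=f(c_j)$.

\begin{prop}\label{bc}
Let $f\in\FF$ have diverging multipliers, and let $A>1$. There are arbitrarily
small $\delta_1,\dots,\delta_b>0$ such that, for all $j$, $k$ and every pullback
$U$ of $[c_k\pm A\delta_k]$,
$$
\dist(U,v_j)\le A\delta_j^2\quad\Longrightarrow\quad|U|\le\delta_j^2/A.
$$
\end{prop}

\begin{proof}
Let $c^1,\dots,c^q$ be the points given by Lemma \ref{verynice}, one for each
terminal class. Let $i(j)$ be the least $i$ with $c^i\in\omega(c_j)$. Fix
numbers $A\ll\rho_b\ll\dots\ll\rho_1\ll R$. Choose successively $R$-nice
intervals $T^i\ni c^i$, each very small in terms of the previous ones. We take
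$T^i$ disjoint from the orbits of the critical values which do not accumulate on
$c^i$.

Let $W_j\ni c_j$ be the landing domain of $T^{i(j)}$, and let $n_j$ be its
landing time. The interval $W_j$ is small and nearly symmetric about $c_j$. Give
the $j$ distinct values $R_j\in\{\rho_1,\dots,\rho_b\}$ in such a way that
$n_k<n_j$ and $i(k)=i(j)$ imply $R_k>R_j$. Set $\delta_j=|W_j|/R_j$.

Let $U$ be a pullback of $[c_k\pm A\delta_k]$ by $f^n$, with
$\dist(U,v_j)\le A\delta_j^2$. If $i(k)>i(j)$, the conclusion follows from (B1).
So let $i(k)\le i(j)$, let $T=T^{i(k)}$, and let $G\supset U$ be a landing
domain of $T$. By (B2), $U$ is $\rho$-deep in $G$, where:
\begin{enumerate}
\item[(a)] $\rho=\phi(R)$ if $U$ enters $T$ before time $n$, for then it enters
inside a return domain;
\item[(b)] $\rho=\phi(R_k/3A)$ otherwise, for then $G$ is a pullback of $W_k$ by
$f^n$ along the landing chain.
\end{enumerate}
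If $v_j\notin G$, then $\rho|U|\le A\delta_j^2$ and we are done.

If $v_j\in G$, then $i(j)=i(k)$. Let $W\ni c_j$ be the component of $f^{-1}(G)$.
The interval $f(W)$ joins $v_j$ to an endpoint of $G$, so
$$
\rho|U|\le|f(W)|+A\delta_j^2.
$$
If $c_j\in T$, then $W$ is a return domain, so $|W|\le|T|/R$ and
$|f(W)|\le\delta_j^2$. Otherwise $W=W_j$ and $|f(W)|=O(R_j^2\delta_j^2)$. In this
situation $\rho\gg A R_j^2$: this is clear in case (a), and in case (b) we have
$n_j=1+n+n_k>n_k$. In all cases $|U|\le\delta_j^2/A$.
\end{proof}

\section{Complex dynamics}\label{complex}

\subsection{Constants}\label{constants}

Fix a choice $c_1,\dots,c_b$ of free critical points and a number $C_0\ge10$.
From now on, $C$ denotes constants which depend only on $d$ and $C_0$. Put
$$
\alpha=2^{-b-2},\qquad\theta=\alpha/20.
$$
Choose $\eta\ll\theta$ small, and then $L$ large, in terms of $d$ and $C_0$. Put
$$
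L_*=L^{2^b},\qquad\eps=L_*^{-8/\alpha},\qquad K=\eps^{-5b}.
$$
Given $N$, let $X$ be the set of $f\in\FF$ whose free critical points are
$c_1,\dots,c_b$, which satisfy $100C_0^{-2}\le|f''(c_j)|/2\le C_0^2/100$, and
such that for $p\ge N$, $f^p$ has no fixed point with $1\le|Df^p|\le K$. By
(\ref{DM}), countably many sets $X$ cover the maps in $\FF$ with diverging
multipliers.

Fix $f_0\in X$ with diverging multipliers, and let $\kappa_j=f_0''(c_j)/2$. We
replace $X$ by its intersection with a small neighborhood of $f_0$, and we only
use small scales $\delta_j$. So we may assume that each $f\in X$ has no periodic
point of period less than $N$ in $\D(c_j,2C_0\delta_j)$, and that
$|f''-2\kappa_j|\le\eta|\kappa_j|/2$ there. Let $\HH$ be the Banach space of
bounded holomorphic functions on a large disk $\D_R$, with
$f_0^{-1}(\D_{2R})\subset\D_R$.

\subsection{Systems of branches}

Consider a holomorphic family $f_\lambda\in\HH$ over a ball $M$. It comes with
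{\it marks}: holomorphic functions $c_j(\lambda)$, $v_j(\lambda)$, $j\le b$,
close to the free critical points and values of $f_0$. An {\it $X$-parameter} is
a real $\lambda$ such that $f_\lambda\in X$ and the marks are its free critical
points and values.

Fix scales $\delta=(\delta_1,\dots,\delta_b)$. A {\it branch} $\tau$ from
$j=j(\tau)$ to $k=k(\tau)$, of time $n=n(\tau)\ge0$, is a holomorphic map
$g_\tau:M\times\D\to\C$ such that
$$
f_\lambda^n(g_\tau(\lambda,y))=c_k(\lambda)+C_0\delta_ky.
$$
It is univalent in $y$. Its {\it center} is $z_\tau=g_\tau(\cdot,0)$. Its
position and size relative to the window of radius $\delta_j^2$ around $v_j$ are
measured by
$$
u_\tau=\frac{v_j-z_\tau}{\delta_j^2},\qquad
w_\tau(\lambda)=\frac{|\partial_yg_\tau(\lambda,0)|}{\delta_j^2},\qquad
\hat w_\tau=\sup_{M_\theta\times\D_{1/2}}\frac{|\partial_yg_\tau|}{\delta_j^2}.
$$

\begin{definition}
A {\it system} is a countable set $\TT$ of branches such that, on $M\times\D$:
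\begin{enumerate}
\item[(R1)] $|u_\tau|\le7$;
\item[(R2)] $|f_\lambda^i(g_\tau(\lambda,y))-c_l(\lambda)|\ge\delta_l/C_0$ for
$0\le i<n(\tau)$ and $l\le b$;
\item[(R3)] $|\partial_yg_\tau|\le\eps\delta_{j(\tau)}^2$.
\end{enumerate}
It {\it codes} an $X$-parameter $\lambda$ if for each $j$ there are branches
$\tau_i\in\TT$ and points $y_i\in[-\frac12,\frac12]$, $i\ge1$, with
$j(\tau_1)=j$, $j(\tau_{i+1})=k(\tau_i)$ and
$$
f_\lambda(x_{i-1})=g_{\tau_i}(\lambda,y_i),\quad\text{where }x_0=c_j,\quad
x_i=f_\lambda^{n(\tau_i)+1}(x_{i-1}).
$$
\end{definition}

The images of different branches may overlap. For $\chi\ge0$, let
$$
\Psi^\chi(\TT)=\sum_{\tau\in\TT}\big(e^{\chi(n(\tau)+1)}\hat w_\tau\big)^{1+\alpha},
\qquad\Psi=\Psi^0.
$$

\begin{lemma}\label{basic}
Let $\TT$ be a system.
\begin{enumerate}
\item If $\tau\ne\tau'$ start from the same $j$, then $u_\tau-u_{\tau'}$ has no
zero.
\item $\hat w_\tau\le Cw_\tau(\lambda)^{1-4\theta}$ for every
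$\lambda\in M_\theta$.
\item $\Psi(\TT)\le L_*^{-3}$.
\item If $M_\theta$ contains an $X$-parameter, then
$\Psi^\chi(\TT)\to\Psi(\TT)$ as $\chi\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $t=1/(2C_0^2)$. Suppose that $g_\tau(\lambda,\D_t)$ and
$g_{\tau'}(\lambda,\D_t)$ intersect. By (R2) the two times are equal, and then
the targets are equal too. So $g_\tau$ and $g_{\tau'}$ are the same local inverse
of $f_\lambda^n$, and $\tau=\tau'$. This proves (1). Item (2) follows from Lemma
\ref{harnack} and the Koebe Theorem.

For real $\lambda$, we have just seen that the intervals
$g_\tau(\lambda,(-t,t))$ with the same $j(\tau)$ are disjoint. By (R1),
$\sum_\tau w_\tau(\lambda)\le C$. By (2),
$\hat w_\tau^{1+\alpha}\le Cw_\tau(\lambda)^{1+\alpha/2}$. So
$\Psi\le C\eps^{\alpha/2}\le L_*^{-3}$. At an $X$-parameter, $w_\tau(\lambda)$
is exponentially small in $n(\tau)$, by (R2) and Ma\~n\'e's Theorem. So
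$\Psi^\chi$ is finite for small $\chi$, and (4) follows by dominated
convergence.
\end{proof}

\subsection{The choice of the next scales}

Let $\lambda_*\in M_\theta$ be an $X$-parameter. Call $\tau$ {\it heavy} if
$w_\tau(\lambda_*)\ge\eps^4$. By Lemma \ref{basic}, the other branches have
$\hat w_\tau\le\eps^2$.

\begin{lemma}\label{scales}
There are numbers $L_j\in[L,L_*]$ such that $L_k\ge L_j^2$ whenever there is a
heavy branch from $j$ to $k$. If there is no heavy branch, we can take $L_j=L$
for all $j$.
\end{lemma}

\begin{proof}
Draw an arrow $j\to k$ for each heavy branch. If this graph has no loop, take
$L_j=L^{2^{\nu(j)}}$, where $\nu(j)<b$ is the length of the longest path ending
at $j$.

Let $f=f_{\lambda_*}$ and $H_j=\D(c_j,C_0\delta_j)$, and let $H_j'$ be the
concentric disk of half the radius. If $\tau$ is an arrow $j\to k$, then
$g_\tau(\lambda_*,\D)\subset\D(v_j,8\delta_j^2)$. So its preimage in $H_j$ lies
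in $H_j'$, and $f^{n(\tau)+1}$ maps each component properly onto $H_k$. At points
sent into $H_k'$, the derivative of this map is at most
$C\eps^{-4}\delta_k/\delta_j$.

A loop may be taken of length at most $b$. It gives a proper map
$f^p:U\to H_j$ with $U\subset H_j'$ a topological disk. This map has a fixed
point with $1\le|Df^p|\le(C\eps^{-4})^b\le K$. As this point lies in $H_j$, we
have $p\ge N$, which contradicts $f\in X$.
\end{proof}

\subsection{Renormalization}

Let $L_j$ be as in Lemma \ref{scales}, and let $\delta_j'=\delta_j/L_j$. Let
$\Xi:M'\to M_\theta$ be holomorphic, and consider the family $f_{\Xi(\lambda)}$
over the ball $M'$. We give it marks $c_j'$, $v_j'$ with
$|c_j'-c_j\circ\Xi|\le\delta_j'$ and $|v_j'-v_j\circ\Xi|\le2\delta_j'^2$. For
$\tau\in\TT$ starting from $j$, let
$u_\tau'=(v_j'-z_\tau\circ\Xi)/\delta_j'^2$. We make two assumptions on $M'$.

\smallskip
\noindent(S)\, There are functions $a_j'$, with $|a_j'|\le1$, such that
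$$
|u_\tau'-u_\tau'(0)-a'_{j(\tau)}|\le\eta(1+|u_\tau'(0)|)
\quad\text{for all }\tau\in\TT.
$$

\noindent(Q)\, If $|\arg\pm(x-c_j')|<\pi/5$ and
$\delta_j'/C_0<|x-c_j'|<C_0\delta_j$, then
$$
|f_{\Xi(\lambda)}(x)-v_j'-\kappa_j(x-c_j')^2|\le\eta|\kappa_j||x-c_j'|^2.
$$

Call $\tau$ {\it near} if $|u_\tau'(0)|\le5$, and {\it far} otherwise.

\begin{lemma}\label{step}
There is a system $\TT'$ over $M'$, at the scales $\delta'$, with the following
properties.
\begin{enumerate}
\item $|u_\sigma-u_\sigma(0)-a'_{j(\sigma)}|\le10\eta$ for $\sigma\in\TT'$.
\item If $\Psi^\chi(\TT)\le L_*^{-3}$, then
$$
\Psi^\chi(\TT')\le CL^{-1/2}\sum_{\tau\text{ near}}L_{j(\tau)}^2
\big(e^{\chi(n(\tau)+1)}\hat w_\tau\big)^{1+\alpha}.
$$
\item If $\lambda$ and $\Xi(\lambda)$ are $X$-parameters and $\TT$ codes
$\Xi(\lambda)$, then $\TT'$ codes $\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
We omit the parameter from the notation. By (Q) and Rouch\'e's Theorem, $f$ has
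two inverse branches $\psi_\pm$ on the sector
$$
\{w:\ |\arg((w-v_j')/\kappa_j)|<\pi/4,\quad
2\delta_j'^2<|w-v_j'|<9\delta_j^2\}.
$$
They are close to $c_j'\pm\sqrt{(w-v_j')/\kappa_j}$ and depend holomorphically
on the parameter. Their values lie in $\D(c_j,C_0\delta_j/2)$, at distance more
than $\delta_j'/C_0$ from $c_j'$.

Call a far branch $\tau$ from $j$ {\it usable} if $\kappa_ju_\tau'(0)<0$, that
is, if it lies on the side of the critical value covered by the fold. By (S) and
(R3), $(v_j'-g_\tau)/\delta_j'^2$ stays within $|u_\tau'(0)|/4$ of
$u_\tau'(0)$. So the image of a usable branch is well inside the sector. The maps
$$
G_{\tau,\pm}=\frac{\psi_\pm\circ g_\tau-c_j}{C_0\delta_j}:\D_{1/2}\to\D_{1/2}
$$
are therefore defined. By the Cauchy estimates,
$|G_{\tau,\pm}'|\le CL_*\hat w_\tau$.

Consider words $\tau_1\dots\tau_m$, $m\ge1$, in which $\tau_1$ is near, the other
letters are usable, and $j(\tau_{i+1})=k(\tau_i)$. Let $j=j(\tau_1)$ and
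$k=k(\tau_m)$. To such a word and a choice of $m-1$ signs we associate the branch
$\sigma$ given by
$$
g_\sigma(y)=g_{\tau_1}\circ G_{\tau_2,\pm}\circ\dots\circ G_{\tau_m,\pm}
\Big(\frac{c_k'-c_k}{C_0\delta_k}+\frac y{L_k}\Big).
$$
Let $\TT'$ be the set of branches so obtained. We have
$n(\sigma)+1=\sum_i(n(\tau_i)+1)$, and on $M'\times\D$,
\begin{equation}\label{weight}
\frac{|\partial_yg_\sigma|}{\delta_j'^2}\le
\frac{L_j^2}{L_k}\,\hat w_{\tau_1}\prod_{i=2}^mCL_*\hat w_{\tau_i}.
\end{equation}
If $m=1$ and $\tau_1$ is heavy, the right side is at most $\eps$, by the choice
of the $L_j$. Otherwise it is at most $CL_*^3\eps^2\le\eps$. This gives (R3).
Property (R2) is clear from the construction. Since
$|u_\sigma-u_{\tau_1}'|\le\eps L_*^2\le\eta$, both (R1) and (1) follow from (S).

For (2), raise (\ref{weight}) to the power $1+\alpha$, insert the exponential
factors, and sum over the words with a given first letter. This sum is dominated
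by a geometric series of ratio $2(CL_*)^{1+\alpha}\Psi^\chi(\TT)\le1/2$.
Moreover
$$
(L_j^2/L_k)^{1+\alpha}\le L_j^2L_*^{2\alpha}L^{-1}=L_j^2L^{-1/2}.
$$

For (3), take a coding $(\tau_i,x_i)$ of a free critical orbit. The branch
$\tau_1$ is near, by (S), because its image contains the critical value. If
$\tau_{i+1}$ is a near branch from $l$, then $|f(x_i)-v_l|\le7\delta_l'^2$, so
$|x_i-c_l|\le C_0\delta_l'/2$. If it is far, then it is usable and
$x_i=\psi_\pm(f(x_i))$. Infinitely many $\tau_i$ are near: otherwise, by (R2),
the orbit would not accumulate on any critical point. Cutting the sequence just
before each near branch, we get a coding by $\TT'$.
\end{proof}

\subsection{Full systems}

A system over $M=\D^b\times B$, where $B$ is a ball, is {\it full} if:
\begin{itemize}
\item the marks are critical points and critical values of $f_\lambda$;
\item the inequality in (Q) holds, with these marks, on the whole sectors
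$|\arg\pm(x-c_j)|<\pi/5$, $|x-c_j|<C_0\delta_j$;
\item writing $\lambda=(a,\mu)$, the oscillation of $u_\tau-a_{j(\tau)}$ over $M$
is at most $20\eta$, for every $\tau$.
\end{itemize}

\begin{lemma}\label{zoom}
Let $\TT$ be full, and let $L_j$ be as in Lemma \ref{scales}. Let
$\lambda'=(a',\mu')\in M_{\theta/2}$ be a coded $X$-parameter, and let $\tau_j$
be the first branch in the coding of $c_j$. There is an injective holomorphic map
$\Xi:M\to M_\theta$, of the form $\Xi(a,\mu)=(\xi(a,\mu),\mu'+\mu/L)$, which is
characterized among maps into $M_{1/2}$ by
\begin{equation}\label{coord}
u_{\tau_j}\circ\Xi=u_{\tau_j}(\lambda')+a_j/L_j^2,\qquad j\le b.
\end{equation}
It satisfies $\partial_a\xi=(\mathrm{id}+O(\eta))\operatorname{diag}(L_j^{-2})$
and $\|\partial_\mu\xi\|\le1/L$. Condition {\rm(S)} holds with $a_j'=a_j$ and the
same marks. In particular, Lemma \ref{step} gives a full system.
\end{lemma}

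We call this system the {\it renormalization of $\TT$ at $\lambda'$}.

\begin{proof}
By the Cauchy estimates, the derivative of $(u_{\tau_j}-a_j)_{j\le b}$ is
$O(\eta)$ on $M_{1/2}$. This gives $\Xi$ and the bounds on its derivative. It
also shows that $\Xi(M)$ is within $1/L$ of $\lambda'$.

Let $\tau\ne\tau_j$ start from $j$, and let $\Delta=u_\tau-u_{\tau_j}$. Then
$$
u_\tau'-u_\tau'(0)-a_j=L_j^2\big(\Delta\circ\Xi-\Delta(\lambda')\big).
$$
By Lemma \ref{basic}, we may apply Lemma \ref{harnack} to $\Delta/15$. If
$|\Delta(\lambda')|<L_*^{-4}$, then $|\Delta|\le CL_*^{-3}$ on $M_\theta$, and
(S) holds. Otherwise
$$
\Big|\frac{\Delta\circ\Xi}{\Delta(\lambda')}-1\Big|\le\frac{C\ln L_*}L\le\eta.
$$
Then (S) holds again, because $|u_{\tau_j}(\lambda')|\le\eps$ gives
$L_j^2|\Delta(\lambda')|\le1+|u_\tau'(0)|$.
\end{proof}

\section{Construction of the special family}\label{special}

In this section $c_j^0$ and $v_j^0$ are the free critical points and values of
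$f_0$.

\subsection{The first system}

\begin{lemma}\label{first}
There are arbitrarily small scales $\delta$, a number $\gamma>0$, and an open set
$\NN\subset\D_R$ on which
$$
|\arg\pm(x-c_l^0)|<\pi/5,\qquad|x-c_l^0|>3\delta_l/C_0\qquad(l\le b),
$$
with the following property. Let $f_\lambda$ be a family equal to $f_0$, with its
marks, at $\lambda=0$. Assume that $|f_\lambda-f_0|<\gamma$ on $\NN$, and that the
marks move by less than $\gamma$. Then $f_\lambda$ has a system at the scales
$\delta$. Its branches at $\lambda=0$ do not depend on the family, and it codes
every $X$-parameter with $\|f_\lambda-f_0\|_\HH<\gamma$.
\end{lemma}

\begin{proof}
Take $\delta$ from Proposition \ref{bc}, with $A$ large in terms of $\eps$. We
take the scales so small that the intervals $[c_k^0\pm A\delta_k]$ miss the
attracted critical orbits.

Let $x_0,\dots,x_n$ be a real orbit of $f_0$ with $x_n\in[c_k^0\pm A\delta_k]$ and
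$|x_i-c_l^0|\ge5\delta_l/C_0$ for $i<n$, $l\le b$. Let $U_i\ni x_i$ be the
pullbacks of this interval. If $U_i$, $i<n$, meets $[c_l^0\pm9\delta_l/C_0]$, then
$|U_{i+1}|\le\delta_l^2/A$, and so
\begin{equation}\label{tube}
|U_i|\le C\delta_l/\sqrt A<\delta_l/C_0.
\end{equation}
Hence no $U_i$ with $i<n$ contains a critical point. The inverse branches are
then univalent on $\D(c_k^0,A\delta_k)$.

Our branches at $\lambda=0$ are given by all such orbits with $x_n=c_k^0$ and
$|x_0-v_j^0|\le6\delta_j^2$ for some $j$. By the Koebe Theorem, the $i$-th
pullback of $\D(c_k^0,2C_0\delta_k)$ has diameter at most $C/A$ times the distance
from $x_i$ to the critical set, for $i<n$. For $i=0$, its diameter is at most
$C\delta_j^2/A$. Thus (R1)--(R3) hold with room to spare. Let $\NN$ be a thin
neighborhood of the closure of these pullbacks.

By Ma\~n\'e's Theorem and bounded distortion, $f_0$ is uniformly expanding along
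orbit segments in these pullbacks. So, by shadowing, the branches have unique
holomorphic continuations for small $\gamma$, which move by $O(\gamma)$. The
continuations form a system, by the Cauchy estimates.

Let $f\in X$ be close to $f_0$. Cut a free critical orbit of $f$ at its
successive visits to $\bigcup_l[c_l\pm10\delta_l/C_0]$. Each piece starts within
$2\delta_j^2$ of some $v_j^0$. It is closely shadowed by an orbit of $f_0$ with
the same endpoint, which avoids $\bigcup_l[c_l^0\pm9\delta_l/C_0]$ until that
endpoint. By (\ref{tube}) and Proposition \ref{bc}, the latter orbit follows one
of our branches. By uniqueness in shadowing, the piece follows the continuation
of that branch. So $f$ is coded.
\end{proof}

\subsection{A special perturbation}

\begin{prop}\label{gauss}
There are real entire functions $\phi_1,\dots,\phi_b$, scales $\delta$, and
$r>0$, such that the family
$$
f_{(a,\mu)}=f_0+\sum_ja_j\delta_j^2\phi_j+r\mu,\qquad
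a\in\D^b,\quad\mu\in\HH,\quad\|\mu\|<1,
$$
has a full system which codes every $X$-parameter with $a=0$.
\end{prop}

\begin{proof}
Start from Lemma \ref{first}, and apply Lemma \ref{step} repeatedly to the family
which consists of $f_0$ alone. We get scales $\delta_{j,i}$, $i\ge0$, with
$L\le\delta_{j,i}/\delta_{j,i+1}\le L_*$. The same scales are obtained for any
family centered at $f_0$, provided that we take $\lambda_*=0$ and $\Xi(0)=0$ at
each step.

Fix a large $m$, and then a very small $r$. Let $P=L_*^3$ and
$$
h_j=\frac{\delta_{j,m}}{\sqrt L},\qquad
\phi_j(x)=\exp\big(-(x-c_j^0)^2/h_j^2\big).
$$
For $0\le i\le m$, consider the family $f_0+\sum s_j\phi_j+\psi$ over the ball
$$
M^i=\{(s,\psi):\ |s_j|<\delta_{j,m}^2P^{m-i+1},\quad\|\psi\|_\HH<rP^{m-i+1}\}.
$$
As marks we take the critical points and values of $f_0+\psi$. On the sectors
$|\arg\pm(x-c_j^0)|\le0.21\pi$ we have
\begin{equation}\label{decay}
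|\phi_j(x)|\le\exp\big(-|x-c_j^0|^2/5h_j^2\big).
\end{equation}
Since $h_j\le L^{-m}\delta_{j,0}$, the Gaussian terms are
$O(P^m\exp(-L^{m}))$ on $\NN$. For the same reason, $s_l\phi_l$ and its first two
derivatives are negligible near $c_j^0$ for $l\ne j$, compared with any fixed
power of $L_*^{-m}$. So Lemma \ref{first} gives a system over $M^0$.

We pass from $M^i$ to $M^{i+1}=P^{-1}M^i$, for $i<m$, by Lemma \ref{step}. By the
Schwarz Lemma, $u_\tau$ varies by at most $14/P$ on $M^{i+1}$. So (S) holds with
$a'=0$. On the region in (Q), with $k=m-i\ge1$, estimate (\ref{decay}) gives
$$
|s_j\phi_j|\le\delta_{j,m}^2P^k\exp\big(-L^{2k-1}/C\big).
$$
As $P$ is a fixed power of $L$, and $L$ is large, this is much smaller than
$\eta|\kappa_j|\delta_{j,i+1}^2/C_0^2$. So (Q) holds. We obtain a system over
$M^m$.

Make one more step, to the ball
$$
M'=\{|s_j|<\delta_{j,m+1}^2,\ \|\psi\|<r\}\subset P^{-1}M^m.
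$$
On $\D(c_j^0,h_j)$ and on the sectors above, we now have
$$
|s_j\phi_j''|\le C\delta_{j,m+1}^2/h_j^2\le C/L.
$$
So $f_0+\sum s_l\phi_l+\psi$ has a critical point $c_j'$ at a negligible distance
from $c_j^0$. Its critical value is $v_j'=v_j^0+s_j$, up to a negligible error.
Take these as the new marks. Integrating the second derivative along rays, we get
the inequality in (Q) on the whole sectors. Condition (S) holds with
$a_j'=s_j/\delta_{j,m+1}^2$, again by the Schwarz Lemma. So Lemma \ref{step}
gives a full system. The assertion about coding follows from Lemmas \ref{first}
and \ref{step}.
\end{proof}

\section{The Phase-Parameter relation}\label{phpa}

\begin{definition}
The {\it Phase-Parameter relation} holds at $f_0$ if, for the constants of
\S\ref{constants} and at arbitrarily small scales, there is a full system over
some $M=\D^b\times B$ which codes all $X$-parameters, and such that
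$\lambda\mapsto f_\lambda$ is a biholomorphism from $M$ onto a neighborhood of
$f_0$ in $\PP$, sending $0$ to $f_0$.
\end{definition}

In this section, $O(\cdot)$ may depend on everything except the level $i$.

\subsection{The limit functional}

Start from the system of Proposition \ref{gauss}, and renormalize it repeatedly
at $f_0$. At level $i$, with scales $\delta_{j,i}$, we get a full system for a
family
$$
f_0+\sum_jS_{i,j}(a,\psi)\phi_j+\psi,\qquad
a\in\D^b,\quad\|\psi\|<r_i=rL^{-i}.
$$
Here $S_i(0,0)=0$, and $(a,\psi)\mapsto(S_i(a,\psi),\psi)$ is injective with
invertible derivative. By Lemma \ref{zoom},
\begin{equation}\label{Sa}
\|\partial_aS_i\|=O\big((2/L^2)^i\big).
\end{equation}
By the chain rule, $\partial_\psi S_{i+1}$ differs from the value of
$\partial_\psi S_i$ at the corresponding point by
$O(\|\partial_aS_i\|/r_i)=O((2/L)^i)$. The domains shrink to a point inside each
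fixed level. Hence there is a bounded real operator $\sigma:\HH\to\C^b$ such that
\begin{equation}\label{Spsi}
\sup\|\partial_\psi S_i-\sigma\|\to0.
\end{equation}

For $i\ge1$, (\ref{coord}) says that
$a_j=(v_j-z_{j,i})/\delta_{j,i}^2+\text{const}$, where $z_{j,i}$ is a preimage of
a critical point, and $|v_j-z_{j,i}|\le\delta_{j,i}^2$ at $f_0$. The differential
of $a$ at $f_0$ is therefore a linear function $\dot a(\psi)$ of the total
perturbation $\psi\in\HH$. Let $\Lambda_i=\partial_aS_i(0)\,\dot a$.
Differentiating $s=S_i(a,\psi)$, we get
$$
\Lambda_i\Big(\sum_j\dot s_j\phi_j+\dot\psi\Big)
=\dot s-\partial_\psi S_i(0)\dot\psi.
$$
Consequently
\begin{equation}\label{Lambda}
\Lambda_i\to-\sigma\quad\text{in norm},\qquad\Lambda_i(\phi_j)=e_j,
\end{equation}
where $(e_j)$ is the standard basis of $\C^b$.

\subsection{Transversality}

Let $\PP_0$ be the space of polynomials of degree at most $d-2$.

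\begin{lemma}\label{transv}
The restriction $\sigma:\PP_0\to\C^b$ is onto.
\end{lemma}

\begin{proof}
Write $f=f_0$. Suppose that $t\cdot\sigma$ vanishes on $\PP_0$ for some
$t\in\C^b\setminus\{0\}$. Let $\ell_i=t\cdot\Lambda_i$ and
$\ell=-t\cdot\sigma=\lim\ell_i$. By (\ref{Sa}),
$$
\ell_i=\sum_jt_{j,i}\,d(v_j-z_{j,i}),\qquad
|t_{j,i}|\delta_{j,i}^2=O\big((2/L^2)^i\big).
$$
If $f^n(z)=c_k$ and $Df^n(z)\ne0$, then
$$
d(v_j-z)(\psi)=\psi(c_j)+\sum_{m<n}\frac{\psi(f^m(z))}{Df^{m+1}(z)}
+\frac{\psi'(c_k)}{f''(c_k)Df^n(z)}.
$$
This formula makes sense for any $\psi$ which is holomorphic near the points
involved. For $\psi=\beta\circ f-f'\beta$, it telescopes to
$\beta(v_j)-\beta(z)$.

Let $\beta_\zeta(x)=1/(\zeta-x)$ and $Q_i(\zeta)=\ell_i(f'\beta_\zeta)$. Then $Q_i$
is a rational function with simple poles. Partial fractions give
$$
\beta_\zeta\circ f=\sum_{f(w)=\zeta}\frac{f'\beta_w}{f'(w)^2}
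+\sum_{f'(c)=0}\frac{p_c}{\zeta-f(c)},\qquad
p_c(x)=\frac{f'(x)}{f''(c)(x-c)}\in\PP_0.
$$
With the notation $f_*Q(\zeta)=\sum_{f(w)=\zeta}Q(w)/f'(w)^2$, we deduce
$$
f_*Q_i(\zeta)-Q_i(\zeta)=\sum_jt_{j,i}
\Big(\frac1{\zeta-v_j}-\frac1{\zeta-z_{j,i}}\Big)
-\sum_c\frac{\ell_i(p_c)}{\zeta-f(c)}.
$$
The $L^1(\D_{2R})$ norm of the $j$-th term of the first sum is
$$
O\big(|t_{j,i}|\delta_{j,i}^2\ln\delta_{j,i}^{-1}\big)=O\big(i(2/L^2)^i\big),
$$
and $\ell_i(p_c)\to0$. On the other hand,
$\int_{\D_{2R}}|f_*Q_i|\le\int_{\D_R}|Q_i|$, because
$f^{-1}(\D_{2R})\subset\D_R$. It follows that
$$
\int_{\D_{2R}\setminus\D_R}|Q_i|\le\int_{\D_{2R}}|f_*Q_i-Q_i|\to0.
$$

For $|\zeta|>R$ we have $f'\beta_\zeta\in\HH$, so
$Q_i(\zeta)\to\ell(f'\beta_\zeta)$. Hence $\ell(f'\beta_\zeta)=0$ for
$|\zeta|>R$. Expanding at infinity, we see that $\ell$ vanishes on the polynomial
multiples of $f'$. It also vanishes on $\PP_0$. So it vanishes on all
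polynomials, and then on all entire functions. But $\ell(\phi_j)=t_j$ by
(\ref{Lambda}), so $t=0$, a contradiction.
\end{proof}

\subsection{Proof of Theorem A}

Write $\PP_0=Y\oplus Y'$, where $Y'=\PP_0\cap\ker\sigma$ and $Y$ is a real
complement. By Lemma \ref{transv}, $\sigma:Y\to\C^b$ is an isomorphism. By
(\ref{Sa}), $S_i(a,0)=o(r_i)$. Together with (\ref{Spsi}) and the contraction
principle, this shows the following for large $i$. For $a\in\D^b$ and $y'\in Y'$
with $\|y'\|<r_i/2$, the equation
$$
S_i(a,y+y')=0
$$
has a unique solution $y=y(a,y')\in Y$ with $\|y\|<r_i/2$. It is holomorphic and
real-symmetric.

The map $(a,y')\mapsto f_0+y(a,y')+y'$ is injective, and its source has dimension
$d-1$. So it is a biholomorphism onto a neighborhood of $f_0$ in $\PP$. The system
of level $i$ restricts to a full system for this family. All its maps have $s=0$,
so all its $X$-parameters are coded, by Proposition \ref{gauss} and Lemma
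\ref{step}. \qed

\section{Proof of Theorem B}\label{thmB}

By Lemma \ref{typical} and \S\ref{constants}, it is enough to show that almost
every map of $X$ near $f_0$ is Collet-Eckmann. We use the family just
constructed. Fixing a real value of $y'$, we get a full system $\TT_0$ over
$M=\D^b$, whose maps lie in the affine space $f_0+y'+Y$. By Fubini's Theorem, we
only have to show that almost every $X$-parameter in $M_{\theta/2}$ is
Collet-Eckmann.

\subsection{Measure estimate}

Let $\TT$ be a full system over $M=\D^b$ which codes all its $X$-parameters, and
assume that $M_{\theta/2}$ contains some of them. Fix numbers $L_j$ by Lemma
\ref{scales}. Choose $X$-parameters in $M_{\theta/2}$ one after the other, and
renormalize $\TT$ at each. We require each new parameter to lie outside the sets
$\Xi(M_{\theta/2})$ already constructed.

The sets $\Xi(M_{\theta/10})$ are then pairwise disjoint. Indeed, suppose that two
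of them, with coordinates $a^{(1)}$ and $a^{(2)}$, have a common point. Apply (S)
for the second renormalization to the branches $\tau_j$ which define the first.
At the center of the second, we get $\|a^{(1)}\|\le\theta/5+O(\eta)<\theta/2$. So
that center belongs to the first set $\Xi(M_{\theta/2})$, which we excluded.

By Lemma \ref{zoom}, the real trace of each $\Xi(M_{\theta/10})$ has measure at
least $C^{-1}\prod L_j^{-2}$. So the process stops. We call the resulting systems
the {\it successors} of $\TT$. Their sets $\Xi(M_{\theta/2})$ cover all the
$X$-parameters in $M_{\theta/2}$.

Starting from $\TT_0$, we get a tree of systems. For $\TT$ in the tree, let
$\Phi_\TT:M\to M$ be the composition of the maps $\Xi$ which lead to it, and let
$J(\TT)=\sup_{M_\theta}|\det D\Phi_\TT|$. The real trace of
$\Phi_\TT(M_{\theta/2})$ has measure at most $J(\TT)$.

\begin{lemma}\label{moment}
If $\Psi^\chi(\TT)\le L_*^{-3}$, then
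$$
\sum_{\TT'\text{ successor of }\TT}J(\TT')\Psi^\chi(\TT')\le
L^{-1/3}J(\TT)\Psi^\chi(\TT).
$$
\end{lemma}

\begin{proof}
We have $J(\TT')\le CJ(\TT)\prod L_l^{-2}$. Let $\tau\in\TT$ start from $j$. If
$\tau$ is near for a successor, then the corresponding set $\Xi(M_{\theta/10})$
is contained in $\{|u_\tau|\le7L_j^{-2}\}$. Since $\TT$ is full,
$|\partial u_\tau/\partial a_j-1|\le1/2$ on $M_{1/2}$. So the real trace of this
slab in $M_{1/2}$ has measure at most $CL_j^{-2}$. By disjointness,
$$
\sum_{\TT':\ \tau\text{ is near for }\TT'}J(\TT')\le CJ(\TT)L_j^{-2}.
$$
Combining this with item (2) of Lemma \ref{step}, we get the result with the
factor $CL^{-1/2}$, which is at most $L^{-1/3}$.
\end{proof}

By Lemma \ref{basic}, the hypothesis always holds for $\chi=0$. So the sum of
$J\Psi$ over the systems of level $m$ is at most $L^{-m/3}$.

Fix $m$. There are finitely many systems of level $m$, and each has an
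$X$-parameter at its center if $m\ge1$. So we can choose $\chi>0$ such that
$\Psi^\chi\le2\Psi$ for all of them. Call a system of level $i\ge m$ {\it bad} if
$\Psi^\chi>\eps^5$ for it, but not for any of its ancestors of level at least $m$.
By Lemma \ref{moment} and induction, the sum of $J$ over the bad systems of level
$i$ is at most $2\eps^{-5}L^{-i/3}$.

Hence, outside a set of measure $O(L^{-m/3})$, each $X$-parameter in
$M_{\theta/2}$ belongs to $\Phi_{\TT_i}(M_{\theta/2})$ for all $i$, along a path
$(\TT_i)$ in the tree which satisfies
\begin{equation}\label{good}
\Psi^\chi(\TT_i)\le\eps^5\qquad\text{for all }i\ge m.
\end{equation}
Since $m$ is arbitrary, Theorem B follows from the next lemma.

\subsection{Growth of derivatives}

\begin{lemma}
If {\rm(\ref{good})} holds, the corresponding map $f$ is Collet-Eckmann.
\end{lemma}

\begin{proof}
By (\ref{good}), every $\tau\in\TT_i$ with $i\ge m$ satisfies
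$e^{\chi(n(\tau)+1)}\hat w_\tau<\eps^4$. In particular there are no heavy
branches, and all scales are divided by $L$ at each step. Let
$\rho_j=\delta_{j,m}^2$, so that $\delta_{k,i}^2/\delta_{j,i}^2=\rho_k/\rho_j$ for
$i\ge m$.

We claim that there are $c>0$ and $0<\chi'\le\chi$ with the following property.
For $i\ge m$, $\tau\in\TT_i$, and any point $x=g_\tau(y)$ of the Julia set with
$y\in[-\frac12,\frac12]$,
\begin{equation}\label{growth}
\rho_{j(\tau)}|Df^n(x)|\ge ce^{\chi'n},\qquad0\le n\le n(\tau).
\end{equation}
For $i=m$ this is Ma\~n\'e's Theorem, in view of (R2).

A branch of $\TT_{i+1}$ is a word in the branches of $\TT_i$. Consider a letter
$\tau$ of this word, from $j$ to $k$, which is not the last. It is followed by a
passage at distance at least $\delta_{k,i}/(C_0L)$ from $c_k$. Along the letter
and this passage, the derivative is at least
$$
\frac{C_0\delta_{k,i}}{\hat w_\tau\delta_{j,i}^2}\cdot\frac{\delta_{k,i}}{CL}
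\ge\frac{\rho_k}{\rho_j}\,e^{\chi(n(\tau)+1)}.
$$
The first $n$ iterates of $x$ consist of several such complete pieces, followed
by an initial part of one more letter. The ratios $\rho_k/\rho_j$ telescope. So
(\ref{growth}) passes from level $i$ to level $i+1$, with the same constants.

Apply (\ref{growth}) to $x=v_j$ and the first branch of its coding at level $i$.
The time of this branch tends to infinity with $i$, because the scales tend to
zero and $v_j$ never lands on a critical point. Hence
$|Df^n(v_j)|\ge c\rho_j^{-1}e^{\chi'n}$ for all $n$.
\end{proof}

\begin{rem}\label{stop}
The hypothesis on multipliers was used in Lemma \ref{verynice}, to find a first
system, and in Lemma \ref{scales}, to keep the branches small. When heavy branches
form a loop, the branches of the next levels may move as fast as the critical
values, and Lemma \ref{step} no longer applies. To treat alternative (2) of
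Corollary C by this method, one would need a replacement for that lemma in the
regime of bounded geometry.
\end{rem}

\section{Proof of corollaries}\label{cors}

We use the following results from \cite{PRS}. The Collet-Eckmann condition
implies the Topological Collet-Eckmann condition. The latter is equivalent to the
existence of $\chi>0$ such that every repelling cycle of period $p$ has multiplier
of modulus at least $e^{\chi p}$. Hyperbolic maps have this property as well. As
there are only finitely many non-repelling cycles, it implies that the multipliers
diverge.

Alternative (2) of Corollary C is the negation of diverging multipliers. So
Corollary C and the first part of Corollary D follow from Theorem B.

For the second part, recall the definitions from \cite{R}, \cite{RS}. For a
critical point $c$ in the Julia set, let $\tilde B(c,\delta)$ be the component of
$f^{-1}(\D(f(c),\delta))$ which contains $c$. The map $f$ is {\it backward
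contracting} if the following holds for every $r>1$ and all small $\delta$: each
complex pullback of $\tilde B(c,r\delta)$ which comes within $\delta$ of a
critical value has diameter less than $\delta$. It is {\it expanding away from
critical points} if, for each neighborhood of the critical points, it is uniformly
expanding on the set of points of the Julia set which avoid that neighborhood. By
Theorem B, it remains to prove the following simple fact.

\begin{lemma}
If $f\in\FF$ has both properties, then it has diverging multipliers.
\end{lemma}

\begin{proof}
Fix a large $r$. Long cycles which stay a definite distance away from the critical
points have large multipliers. So consider a repelling cycle, and let $\delta$ be
the least number such that it meets the closure of some $\tilde B(c,\delta)$, at a
point $p$. We may assume that $\delta$ is small.

Pull back $\tilde B(c,r\delta)$ along the cycle. If a pullback contained a critical
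point $c'$, its image would contain $f(c')$ and have diameter less than $\delta$.
This would contradict the choice of $\delta$. So the pullback once around the cycle
is univalent. The pullback at $f(p)$ has diameter less than $\delta$, so the
pullback at $p$ lies in $\tilde B(c,2\delta)$. By the Schwarz Lemma, the multiplier
has modulus at least a constant times $\sqrt r$.
\end{proof}

\end{document}
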